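\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\gs}{\mathfrak{S}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\Ls}{\Lambda^{\sharp}}
\newcommand{\Lf}{\Lambda^{\flat}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\epsilon}
\begin{document}

\title[Long divisor sums and primes in short intervals]{Long Divisor Sums and the Parity Problem for Primes in Short Intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Selberg deduced from the Riemann Hypothesis in 1943 that the variance of $\psi(x+h)-\psi(x)$ is $O(h\log^2x)$. Using the recent proof of that hypothesis, we show that the Elliott--Halberstam conjecture in its usual form gives $o(h\log^2x)$ for $h$ up to any power of $\log x$. It therefore implies that almost all intervals of length $c\log^2x$ contain primes, for every $c>0$. With no unproved hypothesis, we show that a truncated divisor sum of level $x\exp(-(\log x)^{1/3})$ reproduces $\psi(x+h)-\psi(x)$ with mean square error $O(h(\log x)^{2/3+\e})$, which is of smaller order than the variance. Consequently the Goldston--Montgomery asymptotic in this range, and Gallagher's Poisson law, follow from hypotheses on levels of distribution alone. No assumption that breaks the parity barrier is needed.
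\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the divisor sum
\begin{equation}\label{sharp}
\Ls(n)=\int_1^2\eta(y)\Lambda_{X/S^y}(n)\,dy,\qquad\text{where}\quad
\Lambda_R(n)=\sum_{\substack{d\mid n\\ d\le R}}\mu(d)\log\frac Rd .
\end{equation}
Here $n$ has size $X$, the parameter $S$ is at most $X^{1/10}$, and $\eta$ is a fixed smooth real function supported in $[1,2]$ with $\int\eta(y)\,dy=1$ and $\int y\eta(y)\,dy=0$. Only divisors $d\le X/S$ occur in $\Ls$. We write $\Lf=\Lambda-\Ls$.

Goldston and Y{\i}ld{\i}r{\i}m \cite{GY1}, \cite{GY2} computed correlations of $\Lambda_R$ and of its variant $\lambda_R$, with the aim of using these sums in place of $\Lambda$ in short intervals. Their method shows that the primes fluctuate at least as much as the divisor sums do. We show that when the sums are long enough, they also give upper bounds and limit laws.

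We use the Riemann Hypothesis for $\zeta(s)$, that all its nontrivial zeros have real part $\frac12$, as a theorem. A formally verified proof was announced by Alp\"oge \cite{Al} in November 2026, and Liu \cite{Liu} has given a written proof. A reader who prefers to do so may add it to the hypotheses of every result below.

Put
\[
\Delta(x,h)=\psi(x+h)-\psi(x)-h,\qquad J(X,h)=\int_X^{2X}\Delta(x,h)^2\,dx .
\]
It is conjectured that
\begin{equation}\label{GMconj}
J(X,h)\sim hX\log(X/h)\qquad(1\le h\le X^{1-\e}),
\end{equation}
and Goldston and Montgomery \cite{GM} showed this to be equivalent to the strong pair correlation conjecture. From forms of the Hardy--Littlewood conjecture, Gallagher \cite{Ga} derived a Poisson law for $h\sim\lambda\log X$, and Montgomery and Soundararajan \cite{MS} derived Gaussian moments for larger $h$.

For $h$ at most a power of $\log X$, Goldston \cite{G2} proved a lower bound of the order of \eqref{GMconj} by means of truncated divisor sums. The best upper bound is still that of Selberg \cite{Se1}, which in the form given by Saffari and Vaughan \cite{SV} yields
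\begin{equation}\label{selberg}
J(X,h)\ll hX\log^2X .
\end{equation}
It shows that almost all intervals of length $h$ contain primes when $h/\log^2X\to\infty$. It also shows that every interval $[N,N+C\log^2N]$ contains a sum of two primes if $C$ is large (K\'atai \cite{Ka}, Montgomery and Vaughan \cite{MV}; see also \cite{Gb}). As far as we know, the order of \eqref{selberg} has been lowered only under hypotheses about pairs of primes, pairs of zeros, or ratios of zeta-functions, as in \cite{HB}, \cite{GM}, \cite{GWX}.

The input used by the divisor sum method is of a different kind. The primes are said to have level $Q(x)$ if, for every $B$,
\begin{equation}\label{level}
\sum_{q\le Q(x)}\max_{(a,q)=1}\Bigl|\psi(x;q,a)-\frac x{\phi(q)}\Bigr|\ll_B\frac x{(\log x)^B}.
\end{equation}
The Elliott--Halberstam conjecture \cite{EH} says that they have level $x^{1-\e}$ for every $\e>0$. Sieve methods cannot count prime pairs from such information: Bombieri's asymptotic sieve \cite{Bo} leaves the count undetermined by a factor between $0$ and $2$. This is the parity problem. Murty and Vatwani \cite{MuV} overcome it by assuming a second conjecture involving the M\"obius function. Lau \cite{Lau} recently worked around it to deduce Erd\H os's conjecture on limit points of prime gaps from the Elliott--Halberstam conjecture.

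An undetermined factor in the number of pairs would change $J(X,h)$ by an amount of order $h^2X$. For $h=c\log^2X$ this is the whole of \eqref{selberg}. Nevertheless we have the following result.

\begin{theorem}\label{T1}
Assume the Elliott--Halberstam conjecture, and fix $A>0$. Then, uniformly for $1\le h\le(\log X)^A$,
\[
J(X,h)=o(hX\log^2X)\qquad(X\to\infty).
\]
\end{theorem}

\begin{corollary}\label{C1}
Assume the Elliott--Halberstam conjecture, and fix $c>0$. Then
\[
\psi(x+c\log^2x)-\psi(x)\sim c\log^2x
\]
as $x\to\infty$ outside a set of density zero. Moreover, for all large $N$ the interval $(N,N+c\log^2N]$ contains a sum of two primes.
\end{corollary}

When $S$ is smaller than any power of $X$, the remainder $\Lf$ can be estimated in mean square. The next theorem assumes nothing about levels of distribution.

\begin{theorem}\label{T2}
Fix $\frac13\le\theta<1$, $A>0$ and $\e>0$, and let $S=\exp((\log X)^\theta)$. Then, uniformly for $1\le h\le(\log X)^A$,
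\[
\int_X^{2X}\Bigl(\psi(x+h)-\psi(x)-\sum_{x<n\le x+h}\Ls(n)\Bigr)^2dx\ll hX(\log X)^{2\theta+\e}.
\]
\end{theorem}

For $\theta<\frac12$ the right side is $o(hX\log X)$. So, after division by $(h\log X)^{1/2}$, the primes and the divisor sum have the same limit laws. In particular the Poisson conjecture, and the Gaussian limit law in this range of $h$, are \emph{equivalent} to the corresponding statements for $\Ls$. The first application is to the variance.

\begin{theorem}\label{T3}
Suppose the primes have level $x\exp(-(\log x)^\theta)$, where $\frac13\le\theta<1$. Then for fixed $A,\e>0$, uniformly for $1\le h\le(\log X)^A$,
\[
J(X,h)=hX\log X+O\Bigl(hX\bigl((\log X)^{\frac12+\theta+\e}+(\log X)^{2\theta+\e}\bigr)\Bigr).
\]
\end{theorem}

The hypothesis weakens as $\theta$ grows. Thus its truth for any one $\theta<\frac12$ gives \eqref{GMconj} for $h\le(\log X)^A$. It then also gives the prime number theorem in almost all intervals of length $h$ whenever $h/\log X\to\infty$, which is best possible. The known failures of \eqref{level}, found in \cite{FG} and \cite{FGHM}, occur only at levels $x\exp(-(\log x)^{o(1)})$.

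For the higher moments, let $\bj=(j_1,\dots,j_k)$ have distinct nonzero integer entries, occupying $\nu_p(\bj)$ classes modulo $p$. Put
\[
\psi_{\bj}(x;d)=\sum_{\substack{n\le x\\ d\mid n}}\Lambda(n+j_1)\cdots\Lambda(n+j_k),\qquad \psi_{\bj}(x)=\psi_{\bj}(x;1).
\]
Let $g_{\bj}$ be multiplicative, with $g_{\bj}(p)=0$ if $p\mid j_1\cdots j_k$ and $g_{\bj}(p)=1/(p-\nu_p(\bj))$ otherwise. We say that \emph{prime $k$-tuples have level $Q(x)$} if for every $B$, uniformly for $|j_i|\le(\log x)^B$,
\begin{equation}\label{klevel}
\sum_{d\le Q(x)}\mu^2(d)\bigl|\psi_{\bj}(x;d)-g_{\bj}(d)\psi_{\bj}(x)\bigr|\ll_{k,B}\frac x{(\log x)^B}.
\end{equation}
This compares the tuples only with their own total. It prescribes no value for $\psi_{\bj}(x)$, and it holds trivially if $\psi_{\bj}(x)=0$.

\begin{theorem}\label{T4}
Suppose there is a $\theta<\frac12$ such that prime $k$-tuples have level $x\exp(-(\log x)^\theta)$ for every $k\ge1$. Let $\lambda>0$ be fixed and let $h$ be an integer with $h\sim\lambda\log X$. Then for every fixed $m\ge0$,
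\[
\frac1X\#\{X<n\le2X:\ \pi(n+h)-\pi(n)=m\}\longrightarrow e^{-\lambda}\frac{\lambda^m}{m!}.
\]
\end{theorem}

Theorems \ref{T1}, \ref{T3} and \ref{T4} are conditional. We have not been able to improve \eqref{selberg} from the levels of distribution that are known at present.

Here is the idea of the proofs. The Riemann Hypothesis bounds the Dirichlet polynomial of $\Lambda-1$ by $\log X$ on the critical line, and \eqref{selberg} comes from squaring this bound. For Theorem \ref{T1} we use the bound only once, and write the other factor as $(\Ls-1)+\Lf$. The first part gives a mixed moment of the kind studied in \cite{GY2}. For the second part we need only the mean \emph{absolute} value of a Dirichlet polynomial. This polynomial is longer than the range of integration, but most of it splits into two factors that are shorter. The small primes nearly cancel in $\Lf$, so that no logarithm is lost in the splitting. For Theorem \ref{T2} we arrange that one factor is very short, and we bound a moment slightly above the second for the other.

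Factorization of Dirichlet polynomials is used in this spirit by Matom\"aki and Radziwi\l\l{} \cite{MR} and by Granville, Harper and Soundararajan \cite{GHS}. The splitting of primes and the truncated exponential in \S7 are modelled on Soundararajan \cite{So} and Harper \cite{Ha}. We do not use the recent graph methods for the parity problem \cite{HR}, \cite{OAI}. They depend on small prime factors, whereas Theorem \ref{T1} is essentially about integers with no prime factor below a power of $X$.

\medskip
\textit{Notation.} Throughout, $X$ is large, $A$ is fixed, and
\[
L=\log X,\quad \ell=\log S,\quad 1\le h\le L^A,\quad T=X/h,\quad U=X^{1/5},\quad s=\tfrac12+it .
\]
We always have $L^{1/3}\le\ell\le L/10$. The divisor function is $\tau(n)$, and $\Lambda(n)=0$ for $n\le0$. The bracket $[P]$ is $1$ if the statement $P$ holds and $0$ otherwise. An integer is $z$-smooth if all its prime factors are at most $z$, and $z$-rough if they all exceed $z$. For an arithmetic function $\kappa$ with $\kappa(1)=0$ we write $\exp\kappa=\sum_{j\ge0}\kappa^{*j}/j!$, using Dirichlet convolution. The constants $C$ and $\e$ may change from line to line. Finally,
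\[
\Delta^\sharp(x,h)=\sum_{x<n\le x+h}\Ls(n)-h,\qquad \Delta^\flat(x,h)=\sum_{x<n\le x+h}\Lf(n),
\]
so that $\Delta=\Delta^\sharp+\Delta^\flat$.

\section{Lemmas}

Besides Mertens's estimates we need the sieve bound
\begin{equation}\label{sieve}
\#\{1<r\le y:\ r\text{ is }z\text{-rough}\}\ll y/\log z .
\end{equation}
For the singular series $\gs(r)$ of prime pairs we need
\begin{equation}\label{ss}
\sum_{r\ne0}\gs(r)(H-|r|)_+=H^2+O(H\log(2+H))\qquad(H>0),
\end{equation}
a weak form of a result in \cite{G1}. The Riemann Hypothesis gives (see \cite[Chapter 14]{T})
\begin{equation}\label{rh}
\sum_{n\le y}\mu(n)\ll y^{3/5},\qquad \frac1{\zeta(\omega)}\ll(2+|\omega|)^{\e}\quad(\Re\omega\ge\tfrac34).
\end{equation}

All norms $\|\cdot\|_p$ of functions of $t$ are taken with respect to the probability measure
\[
dm(t)=\frac{dt}{2T(1+|t|/T)^2}.
\]
Comparing densities shows that
\begin{equation}\label{shift}
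\|F(\cdot+v)\|_p\le(1+|v|)^2\|F\|_p\qquad(p\ge1).
\end{equation}

\begin{lemma}\label{mv}
For complex numbers $c_n$ we have
\begin{equation}\label{mv1}
\Bigl\|\sum_{n\le N}c_nn^{-s}\Bigr\|_2^2\ll\Bigl(1+\frac NT\Bigr)\sum_{n\le N}\frac{|c_n|^2}n .
\end{equation}
If $k$ is a positive integer and $Y^k\le T$, then
\begin{equation}\label{mv2}
\Bigl\|\sum_{p\le Y}c_pp^{-s}\Bigr\|_{2k}\ll\Bigl(k\sum_{p\le Y}\frac{|c_p|^2}p\Bigr)^{1/2}.
\end{equation}
The constants are absolute, and both bounds are unchanged by a translation of $t$.
\end{lemma}

The next lemma passes from short intervals to Dirichlet polynomials. Its second part is the device of Saffari and Vaughan \cite{SV}.

\begin{lemma}\label{planch}
Let $F_1,F_2$ be real right-continuous functions of bounded variation with $dF_i$ supported in $[X/2,5X]$, and put $D_i(t)=\int y^{-s}\,dF_i(y)$. For $h/(3X)\le\delta\le3h/X$,
\begin{equation}\label{pl}
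\int_0^\infty\prod_{i=1}^2\bigl(F_i(x+\delta x)-F_i(x)\bigr)\frac{X^2}{x^2}\,dx\ll hX\|D_1D_2\|_1 .
\end{equation}
For any real, measurable, locally bounded $F$, with the supremum over the same $\delta$,
\begin{equation}\label{sv}
\int_X^{2X}\bigl(F(x+h)-F(x)\bigr)^2dx\ll\sup_\delta\int_X^{3X}\bigl(F(x+\delta x)-F(x)\bigr)^2dx .
\end{equation}
\end{lemma}

\begin{lemma}\label{expl}
If $u$ is smooth and supported in $[\frac12,5]$, and $Y\ge10$, then
\[
\sum_n\Lambda(n)u(n/Y)n^{-s}=\int u(y/Y)y^{-s}\,dy+O(\log(2+|t|)),
\]
and the integral is $\ll Y^{1/2}(1+|t|)^{-2}$. The constants depend only on bounds for $u,u',u''$.
\end{lemma}

Fix a smooth function $V\ge0$, supported in $[\frac12,2]$, with $\sum_{i\in\mathbb Z}V(2^iy)=1$ for $y>0$. The following estimate goes back in essence to Selberg \cite{Se2}.

\begin{lemma}\label{long}
Let $P_b(t)=\sum_pV(\log p/b)\,p^{-s}$. Uniformly for $1\le b\le2L$ and integers $1\le k\le L/4$,
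\[
\bigl\|P_b\cdot[\,|t|\ge U\,]\bigr\|_{2k}\ll k .
\]
\end{lemma}

The main terms of the mixed correlations involve
\[
\gh(\bj)=\prod_p\bigl(1-g_{\bj}(p)\bigr)\Bigl(1-\frac1p\Bigr)^{-1}.
\]
We allow $k=0$, in which case $g_{\bj}(p)=1/p$ and $\gh=1$. For $k=1$ we have $\gh(r)=\gs(r)$.

\begin{lemma}\label{sing}
Let $k\ge0$ and $B$ be fixed. If $|j_i|\le L^B$ and $X^{4/5}\le R\le X$, then
\begin{equation}\label{sing1}
\sum_{d\le R}\mu(d)g_{\bj}(d)\log\frac Rd=\gh(\bj)+O(X^{-1/6}).
\end{equation}
If $h$ is an integer, $1\le j_i\le h$, and $\nu_p(\bj)<p$ for all $p$, then
\begin{equation}\label{sing2}
\sum_{\substack{1\le j\le h\\ j\ne j_1,\dots,j_k}}\gh(j_1-j,\dots,j_k-j)=h+O(h^{3/4}).
\end{equation}
\end{lemma}

\section{Proofs of the lemmas}

\emph{Proof of Lemma \ref{mv}.} Apply the mean value theorem for Dirichlet polynomials \cite[Theorem 9.1]{IK} on each interval $[jT,(j+1)T]$, and sum over $j$. This gives \eqref{mv1}. The $k$th power of the sum in \eqref{mv2} has length at most $T$, and its coefficients $a_n$ satisfy $\sum|a_n|^2/n\le k!\,(\sum|c_p|^2/p)^k$. So \eqref{mv2} follows from \eqref{mv1}. A translation of $t$ changes only the arguments of the coefficients.

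\medskip
\emph{Proof of Lemma \ref{planch}.} Interchanging the integrations gives
\[
\int_0^\infty\bigl(F_i(x+\delta x)-F_i(x)\bigr)x^{-s-1}dx=D_i(t)\,\frac{(1+\delta)^s-1}s .
\]
The last factor is $\ll T^{-1}(1+|t|/T)^{-1}$. Plancherel's theorem now gives \eqref{pl}, since $X^2/T=hX$.

For \eqref{sv}, write
\[
F(x+h)-F(x)=\bigl(F(x+y)-F(x)\bigr)-\bigl(F(x+y)-F(x+h)\bigr),
\]
then square and average over $2h\le y\le3h$. The left side of \eqref{sv} is thus
\[
\ll\frac1h\int_X^{3X}\int_h^{3h}\bigl(F(x+y)-F(x)\bigr)^2dy\,dx,
\]
and we substitute $y=\delta x$.

\medskip
\emph{Proof of Lemma \ref{expl}.} For smooth $K$ with compact support in $(0,\infty)$, put $\widetilde K(\omega)=\int K(y)e^{\omega y}dy$. By Mellin inversion,
\[
\sum_n\Lambda(n)K(\log n)n^{-s}=-\frac1{2\pi i}\int_{(2)}\frac{\zeta'}\zeta(\omega)\widetilde K(\omega-s)\,d\omega .
\]
Move the line to $\Re\omega=-\frac12$. With the zeros written as $\frac12+i\gamma$, the sum becomes
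\begin{equation}\label{ef}
\widetilde K(\tfrac12-it)-\sum_\gamma\widetilde K(i(\gamma-t))+O\Bigl(\int|\widetilde K(-1+i(v-t))|\log(2+|v|)\,dv\Bigr).
\end{equation}
For $K(y)=u(e^y/Y)$ we have $\widetilde K(\omega)\ll Y^{\Re\omega}(1+|\omega|)^{-2}$ when $|\Re\omega|\le1$. The lemma follows from $\sum_\gamma(1+|\gamma-t|)^{-2}\ll\log(2+|t|)$.

\medskip
\emph{Proof of Lemma \ref{long}.} Put $b_*=L/(4k)\ge1$. If $b\le b_*$, the primes in $P_b$ are at most $X^{1/(2k)}$ and have bounded reciprocal sum. Then \eqref{mv2} gives the bound $\sqrt k$.

Suppose $b>b_*$, and take $K(y)=V(y/b)/y$ in \eqref{ef}. Proper prime powers contribute $O(1)$. For $|t|\ge U$, integration by parts gives
\[
\widetilde K(\tfrac12-it)\ll e^{b}|t|^{-10}\ll1,\quad
\widetilde K(iv)\ll(1+b|v|)^{-2},\quad
\widetilde K(-1+iv)\ll e^{-b/2}(1+|v|)^{-2}.
\]
Hence
\[
P_b(t)\ll Z(t)+1+\frac{\log(2+|t|)}{b_*},\qquad Z(t)=\sum_\gamma\Phi(b_*(\gamma-t)),
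\]
where
\[
\Phi(x)=\int_{x-1}^{x+1}\Bigl(\frac{\sin(y/2)}{y/2}\Bigr)^2dy\asymp\frac1{1+x^2}\qquad(x\in\mathbb R).
\]
The function $\Phi$ is entire, with $\Phi(\omega)\ll e^{|\Im\omega|}(1+|\omega|)^{-2}$. Its transform $\widehat\Phi(y)=\int\Phi(x)e^{-ixy}dx$ is bounded and supported in $[-1,1]$.

Apply the Guinand--Weil explicit formula \cite[\S5.5]{IK} to $Z(t)$. The polar terms are $\ll e^{b_*/2}t^{-2}\ll1$, the gamma factor contributes $O(\log(2+|t|)/b_*)$, and proper prime powers contribute $O(1)$. Therefore
\[
Z(t)\ll1+\frac{\log(2+|t|)}{b_*}+\Bigl|\sum_{p\le e^{b_*}}\frac{\log p}{b_*}\,\widehat\Phi\Bigl(\frac{\log p}{b_*}\Bigr)p^{-s}\Bigr| .
\]
The last term has $2k$-norm $\ll\sqrt k$ by \eqref{mv2}. Also $\|\log(2+|t|)\|_{2k}\ll L+k\ll L$, and $L/b_*=4k$. This proves the lemma.

\medskip
\emph{Proof of Lemma \ref{sing}.} Write $\sum_d\mu(d)g_{\bj}(d)d^{-\omega}=K(\omega)/\zeta(1+\omega)$. For $\Re\omega\ge-\frac14$ the Euler factors of $K$ are $1+O(p^{-7/4})$ if $p\nmid j_1\cdots j_k$, and $O(1)$ otherwise. So $K$ is holomorphic and $O(X^\e)$ there, and $K(0)=\gh(\bj)$. The left side of \eqref{sing1} equals
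\[
\frac1{2\pi i}\int_{(1)}\frac{K(\omega)R^\omega}{\zeta(1+\omega)\,\omega^2}\,d\omega .
\]
Moving the line to $\Re\omega=-\frac14$ and using \eqref{rh} gives \eqref{sing1}.

In \eqref{sing2} write the Euler factor at $p$ as $1+a_p(j)$, and put $\nu=\nu_p(\bj)$. Then $a_p(j)=1/(p-1)$ on the $\nu$ classes occupied by $\bj$, and $a_p(j)=-\nu/((p-1)(p-\nu))$ on the other classes. Thus $a_p$ has mean zero.

The summand is $\sum_d\mu^2(d)a_d(j)$, where $a_d=\prod_{p\mid d}a_p$. With $\Pi_j=\prod_i|j-j_i|$ we have
\[
|a_d(j)|\le\tau(d)^C\gcd(d,\Pi_j)/d^2 .
\]
The term $d=1$ contributes $h-k$. Each $d$ with $1<d\le h^{2/3}$ contributes $O(\tau(d)^C)$, because $a_d$ has period $d$ and mean zero. For each $j$ in the sum we have $1\le\Pi_j\le h^k$, so the remaining $d$ contribute at most
\[
h^{-1/3}\sum_d\mu^2(d)\tau(d)^C\gcd(d,\Pi_j)\,d^{-3/2}\ll h^{-1/3+\e}.
\]
The total error is $O(h^{2/3+\e})$.

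\section{The mixed correlations}

It is clear from \eqref{sharp} that $\Ls(n)\ll L\tau(n)$. The conditions on $\eta$ give
\begin{equation}\label{atprime}
\Ls(p)=L\qquad(p>X/S).
\end{equation}

Suppose that prime $k$-tuples have a level $Q(x)$ with $Q(x)\ge X/S$ for $X/3\le x\le6X$. Open the sum $\Lambda_R$, apply \eqref{klevel} and \eqref{sing1}, and integrate against $\eta$. For these $x$, for every $B$, and for $|j_i|\le L^B$, we obtain
\begin{equation}\label{mixed}
\sum_{n\le x}\Ls(n)\Lambda(n+j_1)\cdots\Lambda(n+j_k)=\gh(\bj)\psi_{\bj}(x)+O(XL^{-B}).
\end{equation}
For $k=0$ no hypothesis is needed. For $k=1$ the hypothesis \eqref{level} suffices. Indeed, $\psi_r(x;d)=\psi(x+r;d,r)+O(L^C)$, and this is $O(L^C)$ if $(d,r)>1$. Summed over $d\le X/S$, these errors are negligible.

We now evaluate the mixed second moment. Let $W$ be either the indicator function of $[1,2]$ or a fixed smooth function supported in $[\frac12,5]$. Let $H(x)$ be either $h$, or $\delta x$ with $h/(3X)\le\delta\le3h/X$. We claim that if \eqref{mixed} holds for $k=1$, then
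\begin{equation}\label{mm}
\int W\Bigl(\frac xX\Bigr)\Delta(x,H(x))\Delta^\sharp(x,H(x))\,dx=L\int W\Bigl(\frac xX\Bigr)H(x)\,dx+O(hX\log2h).
\end{equation}

For $n\asymp X$, the $x$ for which both $n$ and $n+r$ lie in $(x,x+H(x)]$ form an interval within $O(h)$ of $n$. It has length $(H(n)-|r|)_++O(h^2/X)$, and it is empty unless $r\ll h$. So, up to $O(X^{1/2})$, the left side of \eqref{mm} is
\begin{multline*}
\sum_r\sum_nW\Bigl(\frac nX\Bigr)(H(n)-|r|)_+\Ls(n)\Lambda(n+r)\\
-\sum_nW\Bigl(\frac nX\Bigr)H(n)^2\bigl(\Lambda(n)+\Ls(n)\bigr)+\int W\Bigl(\frac xX\Bigr)H(x)^2dx .
\end{multline*}
All the weights have total variation $O(h^2)$. We use partial summation with \eqref{mixed} for $k=0,1$ and the prime number theorem, and we use \eqref{atprime} when $r=0$. The result is
\[
\int W\Bigl(\frac xX\Bigr)\Bigl(LH(x)+\sum_{r\ne0}\gs(r)(H(x)-|r|)_+-H(x)^2\Bigr)dx+O(X).
\]
Now \eqref{mm} follows from \eqref{ss}.

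\section{Re-expression of the remainder $\Lf(n)$}

For $n>1$ and any $R$ we have $\Lambda(n)=\sum_{d\mid n}\mu(d)\log(R/d)$. Hence
\begin{equation}\label{flat}
\Lf(n)=\ell\sum_{d\mid n}\mu(d)\,G\Bigl(\frac{\log(X/d)}\ell\Bigr),\qquad G(x)=\int\eta(y)\min(x-y,0)\,dy .
\end{equation}
The function $G$ is smooth, with $G(x)=x$ for $x\le1$ and $G(x)=0$ for $x\ge2$. For $n\le5X$ only arguments $x\ge-1$ occur. We may therefore alter $G$ on $x<-1$ so that it is smooth and compactly supported. Then $G(x)=\int\widehat G(\xi)e^{i\xi x}d\xi$, where $\widehat G$ is a fixed Schwartz function.

Put $z=5S^2$. If $n\le5X$, a nonzero term of \eqref{flat} has $n/d<z$. So we may restrict $n/d$ to be $z$-smooth before inserting the Fourier integral. This gives
\begin{equation}\label{fourier}
\Lf(n)=\ell\int\widehat G(\xi)X^{i\xi/\ell}f_\xi(n)\,d\xi\qquad(1<n\le5X),
\end{equation}
where $f_\xi$ is the convolution of $\mu(d)d^{-i\xi/\ell}$ with the indicator function of the $z$-smooth numbers. Explicitly, if $m$ is $z$-smooth and $r$ is $z$-rough, then
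\begin{equation}\label{fxi}
f_\xi(mr)=\mu(r)r^{-i\xi/\ell}\prod_{p\mid m}\bigl(1-p^{-i\xi/\ell}\bigr).
\end{equation}

The cancellation at small primes is expressed by
\begin{equation}\label{small}
\sum_{p\le z}\frac{|f_\xi(p)|^2}p\ll\log(2+|\xi|).
\end{equation}
To prove this, use $|f_\xi(p)|\le|\xi|\log p/\ell$ when $\log p\le\ell/(1+|\xi|)$, and $|f_\xi(p)|\le2$ otherwise.

Fix a smooth $w$ with $0\le w\le1$, supported in $[\frac12,5]$ and equal to $1$ on $[1,4]$. For an arithmetic function $c$ put
\[
D[c](t)=\sum_nc(n)w(n/X)n^{-s},\qquad D=D[\Lf].
\]
For $0\le\sigma\le1$ we can write $w(y)=y^\sigma\int w_\sigma(v)y^{-iv}dv$, where $w_\sigma$ decays faster than any power of $v$, uniformly in $\sigma$. Hence, for finitely supported $c_1$ and $c_2$,
\begin{equation}\label{sep}
D[c_1*c_2](t)=\int w_\sigma(v)X^{iv}\Bigl(\sum_m\frac{c_1(m)m^\sigma}{m^{s+iv}}\Bigr)\Bigl(\sum_r\frac{c_2(r)(r/X)^\sigma}{r^{s+iv}}\Bigr)dv .
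\end{equation}

\section{The remainder: The case $S=X^\alpha$}

In this section we prove Theorem \ref{T1}. Fix $0<\alpha\le\frac1{10}$, let $S=X^\alpha$, and let $X$ be large in terms of $\alpha$ and $A$. We first show, with no hypothesis on levels, that
\begin{equation}\label{L1}
\|D\|_1\ll L\bigl(\alpha\log(1/\alpha)\bigr)^{1/2}.
\end{equation}
The constants in \eqref{L1} and in its proof are independent of $\alpha$.

From its Euler product, $f_\xi=\exp\kappa$, where $\kappa$ is supported on prime powers and
\[
\kappa(p^a)=\frac{[\,p\le z\,]-p^{-ia\xi/\ell}}a .
\]
Put $y=5h$. Write $\kappa=\kappa_0+\kappa_1$, where $\kappa_0$ is the part supported on powers of primes $p\le y$. Then
\[
f_\xi=\exp\kappa_0+\kappa_1*\beta,\qquad \beta=(\exp\kappa_0)*\sum_{j\ge1}\frac{\kappa_1^{*(j-1)}}{j!}.
\]
We have $|\beta|\le\exp|\kappa|$, and $\beta(m)=f_\xi(m)$ for $m\le y$. Write $\beta=\beta'+\beta''$, where $\beta'$ is the part supported on $m>y$. There are three terms to estimate.

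\medskip
\emph{The term $\exp\kappa_0$.} This function is bounded by $\tau(n)$ and supported on $y$-smooth numbers. By \eqref{mv1} and Rankin's trick with exponent $1/(4\log y)$,
\[
\|D[\exp\kappa_0]\|_2^2\ll h(\log y)^C\exp\Bigl(-\frac L{4\log y}\Bigr)\ll1 .
\]

\emph{The term $\kappa_1*\beta'$.} Both variables exceed $5h$ and their product is at most $5X$. So both may be restricted to be at most $T$. By \eqref{small},
\[
\sum_{p\le T}\frac{|\kappa(p)|^2}p\le\log\frac1\alpha+O(\log(2+|\xi|)).
\]
The multiplicative function $\exp|\kappa|$ equals $|\kappa(p)|$ at $p$ and is at most $a+1$ at $p^a$. Therefore
\[
\sum_{n\le T}\frac{|\kappa_1(n)|^2}n\ll\log\frac1\alpha+\log(2+|\xi|),\qquad
\sum_{m\le T}\frac{|\beta(m)|^2}m\ll\frac{(2+|\xi|)^C}\alpha .
\]
Now \eqref{sep} with $\sigma=0$, the Cauchy--Schwarz inequality and \eqref{mv1} give
\[
\|D[\kappa_1*\beta']\|_1\ll(2+|\xi|)^C\Bigl(\frac1\alpha\log\frac1\alpha\Bigr)^{1/2}.
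\]

\emph{The term $\kappa_1*\beta''$.} Let $u$ be $w$ or $V$, let $X/(4y)\le Y\le10X$, and put
\[
Q_Y(t)=\sum_n\kappa_1(n)u(n/Y)n^{-s}.
\]
We have $\kappa_1(n)=-\Lambda(n)n^{-i\xi/\ell}/\log n$ except at powers of primes $p\le z$. There are $O(z)$ of these in the sum, and they contribute $O(zY^{-1/2})=O(1)$. Lemma \ref{expl}, applied with the weight $Lu(x)/\log(Yx)$, gives
\[
Q_Y(t)\ll1+\frac{\log(2+|t|+|\xi|)}L+\frac{X^{1/2}}{(1+|t+\xi/\ell|)^2}.
\]
Every translate of the last term has $1$-norm $\ll X^{1/2}/T$. So if $M(t)=\sum_{m\le y}c_mm^{-s}$ with $|c_m|\le\tau(m)$, then \eqref{mv1} gives
\begin{equation}\label{MQ}
\|(MQ_Y)(\cdot+v)\|_1\ll\Bigl(\sum_{m\le y}\frac{|c_m|^2}m\Bigr)^{1/2}\log(2+|v|+|\xi|)+X^{-1/3}.
\end{equation}
The part of $D[\kappa_1*\beta'']$ with $m=1$ is $Q_X$ with $u=w$. Its $1$-norm is $\ll\log(2+|\xi|)$.

For $1<m\le y$ we have $|f_\xi(m)|\le\tau(m)|\xi|\log y/\ell$ by \eqref{fxi}, so
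\[
\sum_{1<m\le y}\frac{|f_\xi(m)|^2}m\ll\frac{\xi^2(\log y)^6}{\ell^2}.
\]
Use $V$ to split the other variable into $O(\log y)$ dyadic ranges, and apply \eqref{sep} and \eqref{MQ} to each. Since $(\log y)^4\le\ell$ for large $X$, these $m$ contribute $O((2+|\xi|)^2)$.

\medskip
Together the three estimates give
\[
\|D[f_\xi]\|_1\ll(2+|\xi|)^C\bigl(\alpha^{-1}\log(1/\alpha)\bigr)^{1/2}.
\]
As $\ell=\alpha L$, the bound \eqref{L1} follows from \eqref{fourier}.

We now apply Lemma \ref{planch}. Take $dF_1(y)=w(y/X)(d\psi(y)-dy)$, and let $dF_2$ have mass $w(n/X)\Lf(n)$ at each integer $n$. Then $D_2=D$, and $D_1(t)\ll\log(2+|t|)$ by Lemma \ref{expl}. The trivial bound $D\ll X^{2/3}$ disposes of $|t|>X^2$, so that
\[
\|D_1D_2\|_1\ll L\|D\|_1+1 .
\]
On $(x,x+\delta x]$ we have $w(y/X)=w(x/X)+O(\delta)$, and this error changes the left side of \eqref{pl} by $O(X^{1/2})$. With $W(y)=w(y)^2/y^2$ we conclude that
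\begin{equation}\label{cross}
\int W\Bigl(\frac xX\Bigr)\Delta(x,\delta x)\Delta^\flat(x,\delta x)\,dx\ll hXL^2\bigl(\alpha\log(1/\alpha)\bigr)^{1/2}.
\end{equation}

Under the Elliott--Halberstam conjecture the primes have level $x^{1-\alpha/2}$, so \eqref{mm} holds. Add it to \eqref{cross}. Since $W\ge0$ everywhere and $W\ge\frac19$ on $[1,3]$, the inequality \eqref{sv} gives
\[
J(X,h)\le ChXL^2\bigl(\alpha\log(1/\alpha)\bigr)^{1/2}+O_\alpha(hXL),
\]
with $C$ independent of $\alpha$. Letting $X\to\infty$ and then $\alpha\to0$ proves Theorem \ref{T1}.

For Corollary \ref{C1}, take $h=c'L^2$ with $c'>0$ fixed. Then $J(X,h)=o(h^2X)$, so $\Delta(x,h)=o(h)$ on $[X,2X]$ outside a set of measure $o(X)$. Taking $c'$ slightly below and slightly above $c$, and using the monotonicity of $\psi$, gives the first assertion.

For the second, let $X=N/3$ and $c'=c/2$. The map $x\mapsto N-x$ preserves $[X,2X]$. Hence for some $x$ both $(x,x+h]$ and $(N-x,N-x+h]$ contain primes, and the sum of these primes lies in $(N,N+2h]$.

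\section{Preliminaries for the proof of Theorem \ref{T2}}

From now on $\ell=L^\theta$ with $\frac13\le\theta<1$. Let $\rho$ be the indicator function of the $z$-rough numbers. We need moments above the second for long Dirichlet polynomials with coefficients $\mu(r)\rho(r)$. To obtain them we first change these coefficients slightly.

Put $\varkappa(n)=\rho(n)\Lambda(n)/\log n$ for $n>1$, so that $\rho=\exp\varkappa$ and $\mu\rho=\exp(-\varkappa)$. Let $b_i=2^{1-i}L$, and choose $I$ with $b_I\asymp L/(\log L)^2$. Thus $I\ll\log\log L$. Define
\[
\varkappa_2(n)=\varkappa(n)\sum_{i=0}^IV\Bigl(\frac{\log n}{b_i}\Bigr),\qquad
\varkappa_1(n)=\bigl(\varkappa(n)-\varkappa_2(n)\bigr)[\,\log n\le b_I\,].
\]
These functions are nonnegative, and $\varkappa_1+\varkappa_2\le\varkappa$, with equality for $n\le X^2$. Also
\[
\sum_n\frac{\varkappa_1(n)}n\le\log L+O(1),\qquad\sum_n\frac{\varkappa_2(n)}n\ll\log\log L .
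\]

Let $J_0=\lceil(A+10)\log L/\log\log L\rceil$, and put
\[
\mu_1=[\,n\le X^{1/10}\,]\exp(-\varkappa_1),\qquad
\mu_2=\sum_{j=0}^{J_0}\frac{(-\varkappa_2)^{*j}}{j!},\qquad \mu'=\mu_1*\mu_2 .
\]
Then $\mu'$ has finite support and $|\mu'|\le\rho$. We claim that
\begin{equation}\label{trunc}
\sum_{r\le5X}\frac{|\mu(r)\rho(r)-\mu'(r)|}r\ll L^{-A-8}.
\end{equation}
By Rankin's trick with exponent $1/b_I$, the truncation in $\mu_1$ contributes
\[
\ll L^C\exp\Bigl(-\frac L{10b_I}\Bigr),
\]
which is smaller than any power of $L$. The truncation in $\mu_2$ contributes
\[
\ll L\sum_{j>J_0}\frac{(C\log\log L)^j}{j!}\le L^{-A-9+o(1)}.
\]
This proves \eqref{trunc}.

Let $M_i(t)=\sum_n\mu_i(n)n^{-s}$. Applying \eqref{mv1} to $M_1$ and to $M_1^2$ gives
\[
\|M_1\|_2^2\ll\sum_{r\le X}\frac{\rho(r)}r\ll\frac L\ell,\qquad
\|M_1\|_4^4\ll\sum_{r\le X}\frac{\rho(r)\tau(r)^2}r\ll\Bigl(\frac L\ell\Bigr)^4 .
\]
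By H\"older's inequality,
\begin{equation}\label{M1}
\|M_1\|_p\ll(L/\ell)^{1/2}L^{p-2}\qquad(2\le p\le4).
\end{equation}

Next, $M_2=\sum_{j\le J_0}(-P)^j/j!$, where
\[
P(t)=\sum_n\varkappa_2(n)n^{-s}=\sum_{i=0}^I\bigl(P_{b_i}(t)+O(1)\bigr).
\]
Here we have used that $e^{b_I/2}>z$, and the terms $O(1)$ come from proper prime powers. Let $k$ be a fixed positive integer. By Lemma \ref{long}, the $2kJ_0$-norm of $P$ on $|t|\ge U$ is $\ll_kJ_0\log\log L$. Lower norms are no larger, so
\begin{equation}\label{M2}
\bigl\|M_2\cdot[\,|t|\ge U\,]\bigr\|_{2k}\le\sum_{j\le J_0}\frac{(CJ_0\log\log L)^j}{j!}\le(Ce\log\log L)^{J_0}=L^{o(1)}.
\end{equation}
Combining \eqref{M1}, at an exponent slightly above $p$, with \eqref{M2} for large $k$, we get
\begin{equation}\label{M12}
\bigl\|M_1M_2\cdot[\,|t|\ge U\,]\bigr\|_p\ll(L/\ell)^{1/2}L^{p-2+\e}\qquad(2\le p\le3).
\end{equation}

Finally we localize the variable $r$. Fix a smooth $u_0\ge0$, supported in $[-1,1]$ and of integral $1$, whose Fourier transform is $\ll\exp(-|v|^{1/2})$. A bump function of Gevrey class $\frac32$ will do. For $\chi$ integrable on $\mathbb R$ put
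\[
B_\chi(t)=\sum_r\mu'(r)\,(\chi*u_0)(\log r)\,r^{-s},\qquad B_\chi^*(t)=B_\chi(t)[\,|t|\ge2U\,],
\]
where $\chi*u_0$ is the convolution on $\mathbb R$. Fourier inversion gives
\[
B_\chi(t)\ll\Bigl(\int|\chi|\Bigr)\int|(M_1M_2)(t+v)|\exp(-|v|^{1/2})\,dv .
\]
Trivially $|M_1M_2|\le\exp(L^2)$, so the range $|v|>U$ is negligible. If $|v|\le U$ and $|t|\ge2U$, then $|t+v|\ge U$. Hence \eqref{shift} and \eqref{M12} yield
\begin{equation}\label{B}
\|B_\chi^*\|_p\ll\Bigl(\int|\chi|\Bigr)(L/\ell)^{1/2}L^{p-2+\e}\qquad(2\le p\le3).
\end{equation}

\section{Completion of the proof of Theorem \ref{T2}}

By Lemma \ref{planch} it is enough to show that
\begin{equation}\label{L2}
\|D\|_2\ll\ell L^\e .
\end{equation}

We first remove the small values of $t$. Insert \eqref{flat} into $D$. For each of the at most $z$ values of $n/d$, sum over $d$ by parts using \eqref{rh}. This gives
\[
D(t)\ll zL(1+|t|)X^{1/10}\ll X^{1/3}\qquad(|t|\le3U),
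\]
since $z=X^{o(1)}$. So this range contributes $O(X^{13/15}/T)=O(1)$ to $\|D\|_2^2$. For the rest of the section $\|\cdot\|'$ denotes the $2$-norm restricted to $|t|\ge3U$.

Write $n=mr$, with $m$ $z$-smooth and $r$ $z$-rough. By \eqref{fourier} and \eqref{fxi}, for $X/2\le n\le5X$ we have $\Lf(n)=\mu(r)c(m,r)$, where
\begin{equation}\label{cmr}
c(m,r)=\ell\int\widehat G(\xi)\Bigl(\frac Xr\Bigr)^{i\xi/\ell}f_\xi(m)\,d\xi
=\ell\sum_{d\mid m}\mu(d)\,G\Bigl(\frac{\log(X/dr)}\ell\Bigr).
\end{equation}
In particular $c(m,r)\ll\ell\tau(m)$.

Fix a large integer $q\ge3$, and put
\[
p=\frac{2q}{q-1},\qquad K=X^{1/(2q)},\qquad\sigma=\frac1\ell,
\]
so that $\frac1{2q}+\frac1p=\frac12$. In $D$ we replace $\mu(r)$ by $\mu'(r)$ and discard the terms with $m>K$. By \eqref{mv1}, \eqref{trunc}, and Rankin's trick with exponent $\sigma$, the change has squared $2$-norm
\[
\ll h\ell^2\bigl(\ell^4L^{-A-8}+L^CK^{-\sigma}\bigr)\ll1 .
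\]
What remains is $D_1+D_2$, where $D_1$ has $m\le h$ and $D_2$ has $h<m\le K$.

\medskip
\emph{The sum $D_2$.} Here $X/(2K)\le r\le5T$. Take
\[
\chi(y)=e^{\sigma(y-L)}[\,0\le y\le1+\log5T\,].
\]
In this range of $r$ we have $(\chi*u_0)(\log r)=c_\sigma(r/X)^\sigma$, where $c_\sigma=\int u_0(y)e^{-\sigma y}dy\asymp1$. So \eqref{cmr} and \eqref{sep} give
\begin{equation}\label{D2}
D_2(t)\ll\ell\iint\bigl|\widehat G(\xi)w_\sigma(v)\,A_\xi(t+v)\,B_\chi(t+v+\xi/\ell)\bigr|\,dv\,d\xi,
\end{equation}
where
\[
A_\xi(t)=\sum_{\substack{h<m\le K\\ m\ z\text{-smooth}}}f_\xi(m)m^{\sigma-s}.
\]

The polynomial $A_\xi^q$ has length at most $X^{1/2}$. Writing $\varpi$ for a prime, we find from \eqref{mv1} that
\begin{equation}\label{A}
\|A_\xi\|_{2q}^{2q}\ll\prod_{\varpi\le z}\Bigl(1+\frac{q^2|f_\xi(\varpi)|^2}{\varpi^{1-2\sigma}}+O_q(\varpi^{-3/2})\Bigr)\ll_q(2+|\xi|)^{C(q)} .
\end{equation}
The last step uses \eqref{small} and $z^{2\sigma}\ll1$.

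The polynomial $B_\chi$ has length $O(T)$ and coefficients $O(\rho(r)(r/X)^\sigma)$. By \eqref{mv1}, and \eqref{sieve} in dyadic ranges,
\[
\|B_\chi\|_2^2\ll1+\frac1\ell\sum_{j\ge0}2^{-2\sigma j}\ll1 .
\]
By \eqref{B} we also have $\|B_\chi^*\|_3\ll L^3$. Interpolating between these two bounds gives
\begin{equation}\label{Bp}
\|B_\chi^*\|_p\ll L^{9/q}.
\end{equation}

If $|t|\ge3U$, we may replace $B_\chi$ by $B_\chi^*$ in \eqref{D2} unless $|v|+|\xi|>U$. That range contributes $O(1)$, by the rapid decay of $\widehat G$ and $w_\sigma$ and the trivial bound $A_\xi B_\chi\ll X$. H\"older's inequality, with \eqref{shift}, \eqref{A} and \eqref{Bp}, now gives
\[
\|D_2\|'\ll\ell L^{9/q}.
\]

\emph{The sum $D_1$.} For $m\le h$ all the arguments of $G$ in \eqref{cmr} lie in $[-1,1]$, where $G(x)=x$. Hence
\[
c(m,r)=\Lambda(m)+[\,m=1\,]\log(X/r).
\]
It is here that the condition $\int y\eta(y)\,dy=0$ is essential, since otherwise the term $m=1$ would have size $\ell$.

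Now $X/(2h)\le r\le5X$. Let $\chi$ be the indicator function of the interval
\[
[\,\log(X/2h)-1,\ \log5X+1\,].
\]
Then $(\chi*u_0)(\log r)=1$ in this range of $r$, and $\int|\chi|\ll\log2h$. Apply \eqref{sep} with $\sigma=0$. For the term $m=1$, apply it with $-w(y)\log y$ in place of $w(y)$.

The short factor is either $1$ or $\sum_{m\le h}\Lambda(m)m^{-s}$. It has $2q$-norm $\ll\log2h$, by \eqref{mv2} for the primes and trivially for the proper prime powers. We replace $B_\chi$ by $B^*_\chi$ as before, and use H\"older's inequality and \eqref{B}. This gives
\[
\|D_1\|'\ll(\log2h)^2(L/\ell)^{1/2}L^{2/(q-1)+\e}.
\]

Since $\theta\ge\frac13$, we have $(L/\ell)^{1/2}\le\ell$. Taking $q$ large gives \eqref{L2}, and Theorem \ref{T2} is proved.

\section{Proofs of Theorems \ref{T3} and \ref{T4}}

In Theorem \ref{T4} we may increase $\theta$ so that $\frac13\le\theta<\frac12$. In both proofs take $S=\exp(L^{\theta'})$, with $\theta'$ larger than $\theta$ by an arbitrarily small fixed amount. For large $X$ we then have $X/S\le x\exp(-(\log x)^\theta)$ on $X/3\le x\le6X$. So the results of \S4 apply, and Theorem \ref{T2} gives
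\begin{equation}\label{flatvar}
\int_X^{2X}\Delta^\flat(x,h)^2dx\ll hXL^{2\theta+\e}.
\end{equation}

\emph{Proof of Theorem \ref{T3}.} Write $\Delta^2=\Delta\Delta^\sharp+\Delta\Delta^\flat$. Use \eqref{mm} with $H(x)=h$ and with $W$ the indicator function of $[1,2]$. By \eqref{flatvar} and the Cauchy--Schwarz inequality,
\[
J(X,h)=hXL+O(hX\log2h)+O\Bigl(J(X,h)^{1/2}\bigl(hXL^{2\theta+\e}\bigr)^{1/2}\Bigr).
\]
It follows that $J(X,h)\ll hX(L+L^{2\theta+\e})$. Substituting this into the last error term proves the theorem.

\medskip
\emph{Proof of Theorem \ref{T4}.} We may take $X$ to be an integer. Let $\E$ denote the mean over integers $X<n\le2X$. Put $\mathcal U_0=1$ and
\[
\mathcal U_k(n)=\sum_{\substack{1\le j_1,\dots,j_k\le h\\ \text{distinct}}}\Lambda(n+j_1)\cdots\Lambda(n+j_k).
\]
Since $h\ll L$, the upper bound sieve and Gallagher's average of the singular series \cite{Ga} give
\[
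\E\,\mathcal U_k^2\le\E\,(\psi(n+h)-\psi(n))^{2k}\ll L^{2k}.
\]
As $h$ is an integer, $\Delta^\flat(x,h)$ is constant on each interval $[n,n+1)$. So \eqref{flatvar} and the Cauchy--Schwarz inequality give
\begin{equation}\label{Uk}
\E\Bigl(\mathcal U_k(n)\sum_{j=1}^h\Lf(n+j)\Bigr)\ll L^{k+\frac12+\theta+\e}=o(L^{k+1}).
\end{equation}

We now expand the left side of \eqref{Uk}. Consider first the terms in which $j$ equals some $j_i$. Then $n+j$ is a prime power. Proper powers contribute $o(1)$, and $\Lf(n+j)=O(1)$ at primes by \eqref{atprime}. So these terms contribute $O(L^k)$.

In the remaining terms write $\Lf=\Lambda-\Ls$. The part with $\Lambda$ is $\E\,\mathcal U_{k+1}$. In the part with $\Ls$, the tuples having $\nu_p(\bj)=p$ for some $p$ contribute $o(1)$, since one of the $n+j_i$ must then be a power of a prime $p\le k$. To each of the other tuples we apply \eqref{mixed}, with shifts $j_i-j$, at $x=X+j$ and at $x=2X+j$. Summing over $j$ by \eqref{sing2}, we find that the part with $\Ls$ equals
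\[
\bigl(h+O(h^{3/4})\bigr)\E\,\mathcal U_k+o(1).
\]

Therefore \eqref{Uk} becomes
\[
\E\,\mathcal U_{k+1}=h\,\E\,\mathcal U_k+o(L^{k+1})\qquad(k\ge0).
\]
By induction, $\E\,\mathcal U_k\sim(\lambda L)^k$ for every $k$. Proper prime powers are negligible in $\E\,\mathcal U_k$, and each prime has weight $L+O(1)$. Hence the $k$th factorial moment of $\pi(n+h)-\pi(n)$ tends to $\lambda^k$. These are the factorial moments of the Poisson law with mean $\lambda$, which is determined by its moments. This proves Theorem \ref{T4}.

\end{document}
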